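\documentclass[12pt,leqno]{amsart}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\bar{\mathbb{Q}}}
\newcommand{\Zb}{\bar{\mathbb{Z}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\pil}{\pi_{1}^{(\ell)}}
\newcommand{\pig}{\pi_{1}^{\mathrm{geo}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ord}{ord}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
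\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{On curves of large genus with good reduction everywhere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Shafarevich problem for curves when the genus is allowed to vary. Recently, Keller--Pagano and Chenal found arithmetic surfaces over $\Z$ with infinite \'etale fundamental group. Such surfaces necessarily have singular fibers. We construct \emph{smooth} projective curves over rings of integers whose geometric fundamental group is infinite. It follows that a single number field can carry curves of arbitrarily large genus with good reduction at every prime.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:1}

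\subsection{The Shafarevich problem with varying genus}\label{subsec:1.1}

This paper concerns curves over number fields that have no bad prime, and the question of how large their genus can be.

Let $K$ be a number field and $g \geq 2$ an integer. Writing $[X]$ for the $K$-isomorphism class of a smooth projective curve $X$ over $K$, we put
\[
\mathscr{C}(K,g) \coloneqq \{ [X] \mid \text{$X$ has genus $g$ and good reduction at every prime of $O_K$} \}.
\]
Faltings \cite{Fa83} proved that this set is finite, and Abrashkin \cite{Ab88} and Fontaine \cite{Fo85} proved that it is empty for $K=\Q$. On the other hand, Rumely's local-global principle \cite{Ru86,MB89} shows that it is nonempty for some $K$ depending on $g$. One may ask whether the genus really has to be fixed in Faltings' theorem.

\begin{question}\label{q:genus}
For every number field $K$, is $\mathscr{C}(K,g)$ empty for all sufficiently large $g$? Equivalently, are there only finitely many curves of genus at least $2$ over $K$ with good reduction everywhere?
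\end{question}

If one bad prime $p$ is permitted, the modular curves $X_0(p^n)$ give a negative answer. For abelian varieties, products do. Neither construction says anything about Question \ref{q:genus}.

A natural way to increase the genus without creating bad primes is to take finite \'etale covers of a smooth model. For an arithmetic surface $\cX$ over $O_K$ with a section, the relevant covers are governed by the \emph{geometric fundamental group}
\[
\pig(\cX) \coloneqq \ker\bigl(\pi_1(\cX) \to \pi_1(\Spec O_K)\bigr).
\]

\begin{question}\label{q:pi}
Is $\pig(\cX)$ finite for every smooth projective curve $\cX$ over $O_K$ with a section?
\end{question}

Many results point towards finiteness. Katz and Lang \cite{KL81} proved that the geometric part of the abelianized fundamental group is finite. Ihara \cite{Ih94}, Bost \cite{Bo99} and Bost--Charles \cite{BC22} gave criteria for the whole group to be trivial or finite, and Lu \cite{Lu26} proved finiteness for N\'eron models of abelian varieties. When singular fibers are allowed, however, the group can be infinite. This was shown very recently, in answer to questions of Ihara, Frey--Kani--V\"olklein \cite{FKV99} and Bost--Charles.

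\begin{theorem}[Chenal \cite{Ch26}, Keller--Pagano \cite{KP26}]\label{thm:known} \,
\begin{enumerate}
\item There is a proper regular arithmetic surface over $\Z$ with a section whose fundamental group has an infinite pro-$2$ quotient \cite{Ch26}.
\item There is an arithmetic surface over $\Z$ with a section and infinite geometric fundamental group. Its generic fiber has an infinite \'etale tower in which a rational point splits completely, and the logarithm of the conductor is $O(g)$ along the tower \cite{KP26}.
\end{enumerate}
\end{theorem}

We also refer to Steklov \cite{St26} for related results on fundamental groups of arithmetic schemes. Both parts of Theorem \ref{thm:known} rest on the Golod--Shafarevich criterion, and in \cite{Ch26} the infinite quotient comes from the reduction of the curve at $2$. By the theorem of Abrashkin and Fontaine, none of these surfaces is smooth. To our knowledge, Questions \ref{q:genus} and \ref{q:pi} have remained open.

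The difficulty in the smooth case is as follows. A direct application of the Golod--Shafarevich criterion requires a curve whose genus is large compared with the number of generators of the relevant Galois group. The general constructions of curves with good reduction everywhere give no such control on the field of definition.

\subsection{Main result}\label{subsec:1.2}

We answer both questions in the negative. Let $\ell$ be a prime and $\zeta$ a primitive $\ell$-th root of unity, and put
\[
\varpi \coloneqq \zeta-1, \qquad F(u) \coloneqq \frac{(1+\varpi u)^{\ell}-1}{\varpi^{\ell}} \in \Z[\zeta][u].
\]
For a number field $K \ni \zeta$ and $c \in O_K$, let $\cX_c \subset \PP^1 \times \PP^1$ be the curve of bidegree $(\ell,\ell)$ over $O_K$ with affine equation
\[
F(u)F(v)=c.
\]
It has arithmetic genus $(\ell-1)^2$ and the section $e=(\infty,0)$.

\begin{theorem}[=Theorem \ref{thm:proof}]\label{thm:main}
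Let $\ell \geq 7$. There are a number field $K \ni \zeta$ and an element $c \in O_K$ such that $\cX_c$ is smooth over $O_K$, and $\pi_1(\cX_c)$ has an infinite pro-$\ell$ quotient in which $e_{*}\pi_1(\Spec O_K)$ has trivial image. In particular, $\pig(\cX_c)$ is infinite.
\end{theorem}

\begin{corollary}[=Corollary \ref{cor:proof}]\label{cor:main}
Let $\ell$ and $K$ be as in Theorem \ref{thm:main}. For every $n \geq 0$, there is a curve over $K$ of genus $1+\ell^{n+1}(\ell-2)$ with good reduction everywhere. It has at least $\ell^n$ rational points and at least $\ell^n$ automorphisms over $K$.
\end{corollary}

\begin{example}
Take $\ell=7$. Then there is one number field $K$ for which $\mathscr{C}(K,g)$ is nonempty for all
\[
g \in \{ 36,\ 246,\ 1716,\ 12006,\ \dots \}=\{1+5\cdot 7^{n+1} \mid n \geq 0\}.
\]
Smooth members of the family are easy to find. By Lemma \ref{lmm:fibers}, it suffices that $c$ and $1-\varpi^{2\ell}c$ be units, which holds for a root of $c^2+\varpi^{2\ell}c-1$. We make no claim about this particular curve. The parameter in Theorem \ref{thm:main} must also lift to an integral point of a certain open subscheme of a large finite cover of the $c$-line.
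\end{example}

As in \cite{Ch26,KP26}, infiniteness comes from the Golod--Shafarevich criterion. We apply it to the monodromy of the whole family instead of the Galois group of a single curve, and choose $c$ and $K$ only at the end, by Rumely's theorem. No control on $K$ is then needed.

Over $\C$, the curve $\cX_c$ is a cover of the line branched at four points. A cover of $\cX_c$ that stays \'etale in characteristic $\ell$ has to kill the vanishing cycles at $c=0$. We therefore need an infinite quotient that kills these cycles and is invariant under a finite index subgroup of the monodromy group. The latter is free of rank two, so the obvious count gives about $2^n$ relations of degree $n$ in an algebra with two generators. This is exactly the growth rate at which the criterion fails. The main new point, Lemma \ref{lmm:depth}, is that giving the vanishing cycle $3/2$ times the weight of the other generators lowers the growth rate to a number less than $2$.

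The polynomial $F$ is the usual deformation from Artin--Schreier to Kummer theory \cite{SOS89}, and the reduction of $\cX_c$ in characteristic $\ell$ is the curve studied by Subrao \cite{Su75}. The use of weighted degrees, and the fact that relations of large degree are cheap, are familiar in Golod--Shafarevich theory \cite{Er12}. Our commutator estimates are of the type introduced by Andreadakis \cite{An65}.

\medskip

{\bf Notation and Conventions.}
\begin{itemize}
\item We regard $\Qb$ as a subfield of $\C$ and write $\Zb$ for the ring of all algebraic integers. For a number field $K$, we write $O_K$ for its ring of integers and $G_K$ for $\Gal(\Qb/K)$.
\item A \emph{curve} over a scheme is a flat projective morphism whose geometric fibers are connected, reduced and of dimension one.
\item The maximal pro-$\ell$ quotient of $\pi_1$ is denoted by $\pil$. Fundamental groups of curves are based at the given section $e$, so Galois groups act on them by automorphisms.
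\item A homomorphism $\phi$ is \emph{invariant} under an automorphism $\sigma$ of its source if $\phi \circ \sigma=\phi$. Commutators are $[a,b]=aba^{-1}b^{-1}$.
\end{itemize}

\section{Review of standard results}\label{sec:2}

This section collects the known facts that we use. Nothing in it is new.

\subsection{Specialization of fundamental groups}\label{subsec:2.1}

Let $S$ be a normal integral affine noetherian scheme whose function field has characteristic zero. Let $\Omega$ be an algebraic closure of this field, $G$ the corresponding Galois group, and $\bar{S}$ the normalization of $S$ in $\Omega$. Let $\cC$ be a curve over $S$ with a section $e$, and put $\pi \coloneqq \pil(\cC_{\Omega})$.

The local ring $O_s$ of a point $s \in \bar{S}$ is henselian, and its residue field $\kappa(s)$ is algebraically closed. The map $\pi_1(\cC_{\kappa(s)}) \to \pi_1(\cC_{O_s})$ is an isomorphism \cite[Tag 0A48]{Stacks}. We thus obtain the specialization homomorphism and its kernel
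\[
\spe_s \colon \pi \to \pi_s \coloneqq \pil(\cC_{\kappa(s)}), \qquad N_s \coloneqq \ker(\spe_s).
\]

\begin{proposition}[{\cite[Expos\'e X, \S\S 2--3]{SGA1}}]\label{prp:sp} \,
\begin{enumerate}
\item The map $\spe_s$ is surjective. It is bijective if $\cC_{\kappa(s)}$ is smooth and $\kappa(s)$ has characteristic different from $\ell$.
\item If $s'$ lies in the closure of $s$, then $\spe_{s'}$ is the composite of $\spe_s$ with the specialization map $\pi_s \to \pi_{s'}$. In particular, $N_s \subset N_{s'}$.
\item We have $N_{\sigma s}=\sigma N_s$ for $\sigma \in G$, and $\spe_s$ is equivariant for the decomposition group of $s$.
\end{enumerate}
\end{proposition}

In characteristic $\ell$, the target of the specialization map is computed by the following result.

\begin{proposition}[Shafarevich, Deuring--Shafarevich; see \cite{Cr84,Su75}]\label{prp:DS}
Let $C$ be a smooth curve over an algebraically closed field of characteristic $\ell$, and let $\gamma(C)$ be its $\ell$-rank.
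\begin{enumerate}
\item The pro-$\ell$ group $\pil(C)$ is free of rank $\gamma(C)$.
\item If a finite $\ell$-group $A$ acts faithfully on $C$, then
\[
\gamma(C)-1=|A|\bigl(\gamma(C/A)-1\bigr)+\sum_{O}\bigl(|A|-|O|\bigr),
\]
where $O$ runs over the orbits of $A$ on the closed points of $C$.
\end{enumerate}
\end{proposition}

For $S=\Spec O_K$ we have $\bar{S}=\Spec \Zb$, and the subgroups $N_w$ detect which covers extend.

\begin{lemma}\label{lmm:extend}
Let $\cX$ be a smooth curve over $O_K$ with a section $e$. Let $\phi \colon \pil(\cX_{\Qb}) \to \Delta$ be a continuous surjection that is invariant under $G_K$ and kills $N_w$ for every maximal ideal $w$ of $\Zb$. Then $\phi$ is induced by a surjection $\pi_1(\cX) \to \Delta$ that is trivial on $e_*\pi_1(\Spec O_K)$.
\end{lemma}

\begin{proof}
The section gives $\pi_1(\cX_K)=\pi_1(\cX_{\Qb}) \rtimes G_K$. By invariance, $\phi$ extends to a homomorphism $\Phi \colon \pi_1(\cX_K) \to \Delta$ that is trivial on $G_K$. Let $Y \to \cX_K$ be the cover attached to a finite quotient of $\Delta$, and let $\cY$ be the normalization of $\cX$ in $Y$. It suffices to show that $\cY \to \cX$ is \'etale.

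Fix $w$. Let $I_w \subset G_K$ be its inertia group and $O^{\mathrm{sh}} \subset \Qb$ the corresponding strict henselization of $O_K$. The map
\[
\pi_1(\cX_{\Qb}) \rtimes I_w=\pi_1(\cX_{\mathrm{Frac}(O^{\mathrm{sh}})}) \to \pi_1(\cX_{O^{\mathrm{sh}}}) \cong \pi_1(\cX_{\kappa(w)})
\]
is the specialization map on the first factor. It is trivial on $I_w$, because $e$ is defined over the simply connected scheme $\Spec O^{\mathrm{sh}}$. Since $\phi(N_w)=1$, the restriction of $\Phi$ factors through this map. Hence the base change of $Y$ extends to a finite \'etale cover of $\cX_{O^{\mathrm{sh}}}$. That cover is normal, so it equals $\cY_{O^{\mathrm{sh}}}$. As $w$ was arbitrary, $\cY \to \cX$ is \'etale.
\end{proof}

\subsection{Infinite algebras and integral points}\label{subsec:2.2}

For a nonzero noncommutative power series $f$, let $\ord(f)$ be the least degree of a monomial occurring in $f$.

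\begin{theorem}[Golod--Shafarevich \cite{GS64}, Vinberg \cite{Vi65}; see {\cite[\S 2]{Er12}}]\label{thm:GS}
Let $\mathcal{R}$ be a countable family of nonzero elements of $\F_{\ell}\langle\!\langle X,Y \rangle\!\rangle$ of order at least $2$. Suppose that
\[
1-2\tau+\sum_{f \in \mathcal{R}} \tau^{\ord(f)}<0
\]
for some $0<\tau<1$. Then the quotient of $\F_{\ell}\langle\!\langle X,Y \rangle\!\rangle$ by the closed two-sided ideal generated by $\mathcal{R}$ has infinite dimension.
\end{theorem}

\begin{theorem}[Rumely \cite{Ru86}, Moret-Bailly \cite{MB89}]\label{thm:Rumely}
Let $k$ be a number field, and let $V \to \Spec O_k$ be a separated surjective morphism of finite type. Suppose that $V$ is irreducible and $V_k$ is geometrically irreducible. Then $V(O_K) \neq \emptyset$ for some finite extension $K/k$.
\end{theorem}

\section{Proof of main result}\label{sec:3}

From now on, $\ell \geq 7$ is a prime.

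\subsection{Giving extra weight to the vanishing cycle}\label{subsec:3.1}

Let $\Pi$ be the free group on $x_1,x_2,x_3$, and put
\[
x_4 \coloneqq (x_1x_2x_3)^{-1}, \qquad z \coloneqq x_1x_2.
\]
We define two automorphisms of $\Pi$:
\begin{itemize}
\item $T$ fixes $x_3$, and conjugates $x_1$ and $x_2$ by $x_1x_2$;
\item $U$ fixes $x_1$, and conjugates $x_2$ and $x_3$ by $x_2x_3$.
\end{itemize}
Here conjugation by $a$ means $x \mapsto axa^{-1}$. These are two of the standard pure braids on three strands. This subsection is devoted to the following statement.

\begin{proposition}\label{prp:group}
There is a homomorphism $\psi \colon \Pi \to \Gamma$ with dense image in an infinite pro-$\ell$ group $\Gamma$ such that
\begin{enumerate}
\item $\psi(z)=1$, and $\psi(x_i)^{\ell}=1$ for $i=1,\dots,4$;
\item $\psi$ is invariant under a subgroup of finite index in $\langle T,U \rangle$.
\end{enumerate}
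\end{proposition}

Let $\hat{\Pi}$ be the pro-$\ell$ completion of $\Pi$. It is free on $x_1,x_3,z$, so its completed group algebra over $\F_{\ell}$ is
\[
\Lambda=\F_{\ell}\langle\!\langle X,Y,Z \rangle\!\rangle, \qquad X=x_1-1, \quad Y=x_3-1, \quad Z=z-1.
\]
The profinite group $\Aut(\hat{\Pi})$ acts continuously on $\Lambda$. Let $I$ be the augmentation ideal. We give $X$ and $Y$ weight $2$, and $Z$ weight $3$. Let $\Lambda_n$ be the closed span of the monomials of weight at least $n$, and note that
\[
I^n \subset \Lambda_{2n}.
\]
We say that a linear operator $A$ on $\Lambda$ has \emph{depth at least $m$} if $A\Lambda_n \subset \Lambda_{n+m}$ for all $n$. Finally, put
\[
T_0 \coloneqq T, \qquad T_{j+1} \coloneqq [U,T_j], \qquad m_j \coloneqq \max(j+3,\,2j+1).
\]

\begin{lemma}\label{lmm:depth}
The operator $U-1$ has depth at least $1$, and $T_j-1$ has depth at least $m_j$ for every $j \geq 0$.
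\end{lemma}

\begin{proof}
Let $\sigma \in \Aut(\hat{\Pi})$ and $m \geq 0$. Substituting into a monomial and expanding, we see that $\sigma-1$ has depth at least $m$ as soon as
\begin{equation}\label{eq:crit}
\sigma X-X \in \Lambda_{m+2}, \qquad \sigma Y-Y \in \Lambda_{m+2}, \qquad \sigma Z-Z \in \Lambda_{m+3}.
\end{equation}
Both $T$ and $U$ act trivially on the abelianization of $\Pi$. Hence $T-1$ and $U-1$ map $I^n$ into $I^{n+1}$ for all $n$. Since $I^2 \subset \Lambda_4$, the criterion \eqref{eq:crit} shows that $U-1$ has depth at least $1$. The automorphism $T$ fixes $Y$ and $Z$, and
\[
TX-X=(ZX-XZ)z^{-1} \in \Lambda_5.
\]
So $T-1$ has depth at least $3$. In particular, $T$ and $U$ preserve the filtrations $(I^n)$ and $(\Lambda_n)$. So do their inverses, since the steps of both filtrations have finite codimension.

Now we use the identity
\[
T_{j+1}-1=\bigl((U-1)(T_j-1)-(T_j-1)(U-1)\bigr)U^{-1}T_j^{-1}
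\]
for each of the two filtrations. By induction on $j$, it shows that $T_j-1$ has depth at least $j+3$, and also that $(T_j-1)I^n \subset I^{n+j+1}$ for all $n$. By the latter inclusion, $T_j-1$ sends $X$, $Y$ and $Z$ into $I^{j+2} \subset \Lambda_{2j+4}$. Thus \eqref{eq:crit} holds for $\sigma=T_j$ and $m=2j+1$.
\end{proof}

The sequence $(m_j)$ is $3,4,5,7,9,\dots$, so for $0<\theta<1$ we have
\[
M(\theta) \coloneqq \sum_{j \geq 0} \theta^{m_j}=\theta^3+\theta^4+\frac{\theta^5}{1-\theta^2}.
\]
What makes the argument work is that $M(1/\sqrt{2})=1/4+1/\sqrt{2}$ is less than $1$.

\begin{proof}[Proof of Proposition \ref{prp:group}]
Take $\theta=0.7135$. Then $M(\theta)<0.3633+0.2592+0.3767$, while $2\theta^2>1.0181$ and $2\theta^{14}<0.0178$. As $\ell \geq 7$, we obtain
\begin{equation}\label{eq:num}
M(\theta)<1 \qquad \text{and} \qquad 1-2\theta^2+2\theta^{2\ell}<0.
\end{equation}

Consider the tuples $\alpha=(j_1,\dots,j_r;n;W)$, where $r,j_1,\dots,j_r,n$ are nonnegative integers and $W \in \{X,Y,Z\}$. We put
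\[
f_{\alpha} \coloneqq (T_{j_1}-1)\cdots(T_{j_r}-1)(U-1)^n W, \qquad
\wt(\alpha) \coloneqq 2+n+m_{j_1}+\dots+m_{j_r}.
\]
By Lemma \ref{lmm:depth}, $f_{\alpha} \in \Lambda_{\wt(\alpha)}$. By \eqref{eq:num},
\[
\sum_{\alpha} \theta^{\wt(\alpha)}=\frac{3\theta^2}{(1-\theta)(1-M(\theta))}<\infty.
\]
We can therefore choose an integer $d \geq 4$ such that
\begin{equation}\label{eq:tail}
1-2\theta^2+2\theta^{2\ell}+\sum_{\wt(\alpha) \geq d} \theta^{\wt(\alpha)}<0.
\end{equation}
Let $\mathfrak{a} \subset \Lambda$ be the closed two-sided ideal generated by $Z$, $X^{\ell}$, $Y^{\ell}$ and the $f_{\alpha}$ with $\wt(\alpha) \geq d$. Let $\Gamma$ be the image of $\hat{\Pi}$ in $(\Lambda/\mathfrak{a})^{\times}$, and let $\psi \colon \Pi \to \Gamma$ be the natural map.

First, we show that $\Gamma$ is infinite. The image of $f_{\alpha}$ in $\Lambda/(Z)=\F_{\ell}\langle\!\langle X,Y \rangle\!\rangle$ is zero or has order at least $\wt(\alpha)/2$. So \eqref{eq:tail} allows us to apply Theorem \ref{thm:GS} with $\tau=\theta^2$, and $\Lambda/\mathfrak{a}$ has infinite dimension. Since the linear span of $\Gamma$ is dense in $\Lambda/\mathfrak{a}$, the group $\Gamma$ is infinite.

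Secondly, we have $z=1+Z$, $x_1^{\ell}=1+X^{\ell}$ and $x_3^{\ell}=1+Y^{\ell}$, while $x_2=x_1^{-1}z$ and $x_4=x_3^{-1}z^{-1}$. This gives (1).

It remains to prove (2). Let $\mathcal{P}$ be the closure of $\langle T,U \rangle$ in $\Aut(\hat{\Pi})$. Because $UT_j=T_{j+1}T_jU$, the products
\[
T_{j_1}\cdots T_{j_r}U^n \qquad (r,n \geq 0)
\]
form a monoid containing $T$ and $U$. A closed submonoid of a profinite group is a subgroup, so these products are dense in $\mathcal{P}$. Let $V \subset \Lambda$ be the closed span of all the $f_{\alpha}$. Writing $T_j=1+(T_j-1)$ and $U=1+(U-1)$, we see that each of the above products sends $X$, $Y$ and $Z$ into $V$. By continuity, so does every element of $\mathcal{P}$.

Let $V_d \subset \mathfrak{a}$ be the closed span of the $f_{\alpha}$ with $\wt(\alpha) \geq d$. Only finitely many tuples have $\wt(\alpha)<d$. Hence $V_d$ is closed of finite index in $V$, and so it is open in $V$. For $W \in \{X,Y,Z\}$, the map
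\[
\mathcal{P} \to V, \qquad \sigma \mapsto \sigma W-W
\]
is continuous and sends $1$ to $0$. Consequently, there is an open subgroup $\mathcal{P}' \subset \mathcal{P}$ on which all three maps take values in $V_d$. For $\sigma \in \mathcal{P}' \cap \langle T,U \rangle$, the homomorphisms $\psi \circ \sigma$ and $\psi$ agree on $x_1$, $x_3$ and $z$, so they are equal.
\end{proof}

\subsection{An infinite quotient for the generic curve}\label{subsec:3.2}

Put $k \coloneqq \Q(\zeta)$. We now treat $c$ as an indeterminate and set
\[
\lambda \coloneqq \varpi^{2\ell}c, \qquad B \coloneqq \Spec O_k[c,(1-\lambda)^{-1}].
\]
Note that $B$ contains the locus $c=0$. Let $\cC \subset \PP^1 \times \PP^1 \times B$ be the divisor of bidegree $(\ell,\ell)$ with affine equation $F(u)F(v)=c$. We have
\[
F(u)=\prod_{i=0}^{\ell-1}(u-\epsilon_i), \qquad \epsilon_i=\frac{\zeta^i-1}{\zeta-1}, \qquad F'(u)=\frac{\ell}{\varpi^{\ell-1}}(1+\varpi u)^{\ell-1}.
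\]
The element $\ell/\varpi^{\ell-1}$ and the differences $\epsilon_i-\epsilon_j$ with $i \neq j$ are units of $O_k$. Also $\epsilon_i \equiv i \bmod \varpi$, so $F(u) \equiv u^{\ell}-u \bmod \varpi$.

\begin{lemma}\label{lmm:fibers}
The scheme $\cC$ is a curve over $B$ of arithmetic genus $(\ell-1)^2$, with the section $e=(\infty,0)$. Moreover:
\begin{enumerate}
\item $\cC \to B$ is smooth over the locus $c \neq 0$.
\item If $C$ is a geometric fiber on which $c=0$ or $\ell=0$, then $\pil(C)$ is a free pro-$\ell$ group of rank $(\ell-1)^2$.
\item If $C_0$ is the fiber over the $k$-point $c=0$, then $G_k$ acts trivially on $\pil(C_{0,\Qb})$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $F$ is monic, every fiber is a divisor of bidegree $(\ell,\ell)$. So $\cC \to B$ is flat, and its geometric fibers are connected of arithmetic genus $(\ell-1)^2$. The descriptions below show that they are reduced.

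No fiber contains $(\infty,\infty)$. At a point with $u=\infty$ we have $F(v)=0$, hence $F'(v) \neq 0$, and the fiber is smooth there. The case $v=\infty$ is symmetric. If $c \neq 0$, then at a singular point of the affine part we must have $F'(u)=F'(v)=0$, that is, $1+\varpi u=1+\varpi v=0$. Then $\varpi^{\ell}F(u)=\varpi^{\ell}F(v)=-1$, and so $\lambda=1$, which is excluded on $B$. This proves (1).

A fiber with $c=0$ is the union of the $2\ell$ distinct lines $u=\epsilon_i$ and $v=\epsilon_j$, which meet in $\ell^2$ nodes. Its geometric fundamental group is the profinite completion of the fundamental group of its dual graph, which is free of rank $\ell^2-2\ell+1$. Every finite \'etale cover of $C_{0,\Qb}$ is obtained by gluing trivial covers of the lines at the nodes. As all the lines and nodes are defined over $k$, such a cover descends to a cover of $C_0$ in which all points above $e$ are $k$-rational. This proves (3), and (2) for $c=0$.

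Finally, a fiber with $\ell=0$ and $c \neq 0$ is the smooth curve
\[
(u^{\ell}-u)(v^{\ell}-v)=c.
\]
The group $\F_{\ell}^2$ acts on it by translations, with quotient of genus zero. The action is free outside the two orbits $u=\infty$ and $v=\infty$, each of which has $\ell$ points. By Proposition \ref{prp:DS}, its group $\pil$ is free of rank $1-\ell^2+2(\ell^2-\ell)=(\ell-1)^2$.
\end{proof}

We apply Section \ref{subsec:2.1} to $\cC \to B$. For $\Omega$ we take the algebraic closure of $k(\lambda)$ in the field of convergent Puiseux series in $\lambda$, whose elements we view as germs of functions of small real $\lambda>0$. Thus
\[
G=\Gal(\Omega/k(\lambda)), \qquad \pi=\pil(\cC_{\Omega}).
\]
Let $s_0 \in \bar{B}$ be the point given by evaluation at $\lambda=0$. It lies over the $k$-point $c=0$ of $B$.

\begin{proposition}\label{prp:generic}
There is a continuous surjection $\phi \colon \pi \to \Delta$ onto an infinite pro-$\ell$ group such that
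\begin{enumerate}
\item $\phi(N_{s_0})=1$;
\item the subgroup $H \coloneqq \{ \sigma \in G \mid \phi \circ \sigma=\phi \}$ is open in $G$ and maps onto $G_k$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $\lambda \in \C \setminus \{1\}$, write $C_{\lambda}$ for the complex fiber, and let $\pi_1^{\mathrm{top}}$ denote the topological fundamental group. Fix a small real number $\lambda_0>0$. By the Riemann existence theorem \cite[Expos\'e XII]{SGA1}, $\pi$ is the pro-$\ell$ completion of $\pi_1^{\mathrm{top}}(C_{\lambda_0})$. Under this identification:
\begin{enumerate}
\item[(a)] $G^{\mathrm{geo}} \coloneqq \Gal(\Omega/\Qb(\lambda))$ acts on $\pi$ through the profinite completion of $\pi_1^{\mathrm{top}}(\C \setminus \{0,1\},\lambda_0)$, by the topological monodromy.
\item[(b)] $\spe_{s_0}$ is the completion of the map $\pi_1^{\mathrm{top}}(C_{\lambda_0}) \to \pi_1^{\mathrm{top}}(C_0)$ obtained by retracting the family over a small disc onto its central fiber. So $N_{s_0}$ is the closed normal subgroup generated by the vanishing cycles.
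\end{enumerate}

Let us describe these objects in terms of $\Pi$. Put $p=1+\varpi u$ and $q=1+\varpi v$, so that $C_{\lambda}$ has the equation $(p^{\ell}-1)(q^{\ell}-1)=\lambda$. For $\lambda \neq 0$, the function $t=1-p^{\ell}$ exhibits $C_{\lambda}$ as the Galois cover
\[
p^{\ell}=1-t, \qquad q^{\ell}=1-\frac{\lambda}{t}
\]
of the $t$-line. It has degree $\ell^2$, and is ramified with index $\ell$ over each of $0,\lambda,1,\infty$. The point $e$ lies over $t=\infty$.

Identify $\Pi$ with the fundamental group of $\C \setminus \{0,\lambda_0,1\}$, based at the image of a point of $C_{\lambda_0}$ close to $e$. We take for $x_1,x_2,x_3$ the standard loops around $0,\lambda_0,1$, so that $x_1x_2$ encircles the segment $[0,\lambda_0]$ and $x_2x_3$ encircles $[\lambda_0,1]$. Then $\pi_1^{\mathrm{top}}(C_{\lambda_0})$ is a subgroup of index $\ell^2$ in
\[
\Pi/\langle\!\langle x_1^{\ell},x_2^{\ell},x_3^{\ell},x_4^{\ell} \rangle\!\rangle .
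\]
The map $\psi$ of Proposition \ref{prp:group} factors through this quotient. Restricting it and passing to the completion, we obtain a surjection $\phi \colon \pi \to \Delta$, where $\Delta$ is a closed subgroup of finite index in $\Gamma$. In particular, $\Delta$ is infinite.

The nodes of $C_0$ are the points with $p^{\ell}=q^{\ell}=1$. The corresponding vanishing cycles are the $\ell^2$ components of the locus $|p^{\ell}-1|=|q^{\ell}-1|=\sqrt{\lambda_0}$ in $C_{\lambda_0}$. These are the lifts of the circle $|t|=\sqrt{\lambda_0}$, which encloses $0$ and $\lambda_0$ but not $1$. Hence each of them is represented by a conjugate of $z^{\pm 1}$. Since $\psi(z)=1$, assertion (1) follows from (b).

The group $\pi_1^{\mathrm{top}}(\C \setminus \{0,1\},\lambda_0)$ is generated by the standard loops around $0$ and around $1$. Each is realized by an isotopy of the $t$-line that is supported in $|t|<2$, fixes $0$ and $1$, and drags $\lambda_0$ along the loop. The resulting homeomorphisms are the Dehn twists about $x_1x_2$ and $x_2x_3$, which act on $\Pi$ by $T^{\pm 1}$ and $U^{\pm 1}$. The isotopies lift to the family $C_{\lambda}$. Near $e$, the lifts are constant in the local coordinate $1/p$. Therefore the monodromy action on $\pi_1^{\mathrm{top}}(C_{\lambda_0})$ is induced by $T^{\pm 1}$ and $U^{\pm 1}$. The group $H$ is closed, so Proposition \ref{prp:group} (2) and (a) show that $H \cap G^{\mathrm{geo}}$ has finite index in $G^{\mathrm{geo}}$.

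Let $D \subset G$ be the decomposition group of $s_0$. It acts trivially on $\pi_{s_0}$ by Lemma \ref{lmm:fibers} (3). Since $\spe_{s_0}$ is $D$-equivariant and $\phi$ factors through it, we have $D \subset H$. Now $D$ maps onto $G_k=G/G^{\mathrm{geo}}$, and hence so does $H$. It follows that $[G:H]=[G^{\mathrm{geo}}:H \cap G^{\mathrm{geo}}]$ is finite, and $H$ is open.
\end{proof}

\subsection{Proof of the existence of smooth towers}\label{subsec:3.3}

Let $\phi$ and $H$ be as in Proposition \ref{prp:generic}, and let $B'$ be the normalization of $B$ in $\Omega^H$. It is finite over $B$. Since $H$ maps onto $G_k$, the curve $B'_k$ is geometrically irreducible. As $B'$ is normal, the integral morphism $\bar{B} \to B'$ satisfies going-up and going-down, and its fibers are the $H$-orbits.

Let $E \subset B'$ be the closure of the image of $s_0$. It maps onto $\Spec O_k$, so we can choose a point $\mathfrak{m} \in E$ of characteristic $\ell$. Let $\Xi$ be an irreducible component of the fiber of $B'$ over $(\varpi)$ that passes through $\mathfrak{m}$. We define the open subscheme
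\[
B^{\circ} \subset B'
\]
by removing the locus $c=0$ and all irreducible components of the fiber over $(\varpi)$ other than $\Xi$.

\begin{lemma}\label{lmm:open} \,
\begin{enumerate}
\item The morphism $B^{\circ} \to \Spec O_k$ is surjective.
\item If $s \in \bar{B}$ lies over a point of $B^{\circ}$, then $\phi(N_s)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every fiber of $B \to \Spec O_k$ has a point with $c \neq 0$, and $B' \to B$ is surjective. This proves (1) away from $(\varpi)$. By going-down for $B' \to B$, the generic point of $\Xi$ lies over the generic point of the fiber of $B$ over $(\varpi)$. So $c \neq 0$ there, and this point belongs to $B^{\circ}$.

We turn to (2). If $\kappa(s)$ has characteristic different from $\ell$, then $N_s=1$ by Lemma \ref{lmm:fibers} (1) and Proposition \ref{prp:sp} (1).

Let us call a point of $\bar{B}$ \emph{special} if $c$ or $\ell$ vanishes at it. Suppose that $a$ is special and $b$ lies in the closure of $a$. By Proposition \ref{prp:sp} and Lemma \ref{lmm:fibers} (2), the map $\pi/N_a \to \pi/N_b$ is a surjection between free pro-$\ell$ groups of the same finite rank. It is therefore an isomorphism, and
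\begin{equation}\label{eq:const}
N_a=N_b.
\end{equation}

Now suppose that $\kappa(s)$ has characteristic $\ell$, so that $s$ lies over a point of $\Xi$. We choose three further points of $\bar{B}$:
\begin{itemize}
\item by going-down, a point $\xi$ over the generic point of $\Xi$ whose closure contains $s$;
\item by going-up, a point $\tilde{\mathfrak{m}}$ over $\mathfrak{m}$ in the closure of $\xi$;
\item by going-down, a point $s_0'$ over the generic point of $E$ whose closure contains $\tilde{\mathfrak{m}}$.
\end{itemize}
The points $\xi$ and $s_0'$ are special, and $s_0'=\sigma s_0$ for some $\sigma \in H$. Applying \eqref{eq:const} three times, we find
\[
N_s=N_{\xi}=N_{\tilde{\mathfrak{m}}}=N_{s_0'}=\sigma N_{s_0}.
\]
Since $\phi \circ \sigma=\phi$ and $\phi(N_{s_0})=1$, the assertion follows.
\end{proof}

\begin{theorem}[=Theorem \ref{thm:main}]\label{thm:proof}
There are a finite extension $K/k$ and an element $c \in O_K$ such that $\cX_c$ is smooth over $O_K$, and there is a surjection $\pi_1(\cX_c) \to \Delta$ that is trivial on $e_*\pi_1(\Spec O_K)$. Its restrictions to $\pi_1(\cX_{c,\Qb})$ and to $\pig(\cX_c)$ are surjective.
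\end{theorem}

\begin{proof}
By Lemma \ref{lmm:open} (1), Theorem \ref{thm:Rumely} applies to $B^{\circ}$. It gives a finite extension $K/k$ and a point $x \in B^{\circ}(O_K)$. The pullback of $\cC$ along $x$ is $\cX \coloneqq \cX_{c(x)}$. Since $c$ is invertible on $B^{\circ}$, this curve is smooth over $O_K$ by Lemma \ref{lmm:fibers} (1).

As $\bar{B}$ is integral over $B'$, the point $x$ lifts to a morphism $\bar{x} \colon \Spec \Zb \to \bar{B}$. Let $s_1$ be the image of the generic point. Then $\bar{x}$ identifies $\kappa(s_1)$ with $\Qb$, and Proposition \ref{prp:sp} (1) gives an isomorphism
\[
\spe_{s_1} \colon \pi \xrightarrow{\ \sim\ } \pil(\cX_{\Qb}).
\]
We use it to regard $\phi$ as a surjection $\pil(\cX_{\Qb}) \to \Delta$, and check the two hypotheses of Lemma \ref{lmm:extend}.

\begin{enumerate}
\item Let $K_0 \subset K$ be the residue field of the image of $s_1$ in $B'$. The decomposition group of $s_1$ in $H$ maps onto $G_{K_0}$, which contains $G_K$. By Proposition \ref{prp:sp} (3), $\phi$ is invariant under $G_K$.
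\item Let $w$ be a maximal ideal of $\Zb$. By Proposition \ref{prp:sp} (2), the subgroup $N_w \subset \pil(\cX_{\Qb})$ corresponds to $N_{\bar{x}(w)} \subset \pi$. The point $\bar{x}(w)$ lies over $B^{\circ}$, so $\phi(N_w)=1$ by Lemma \ref{lmm:open} (2).
\end{enumerate}

Lemma \ref{lmm:extend} now gives the required surjection. It restricts to $\phi$ on $\pi_1(\cX_{\Qb})$, whose image in $\pi_1(\cX)$ lies in $\pig(\cX)$. This proves the last assertion.
\end{proof}

\begin{corollary}[=Corollary \ref{cor:main}]\label{cor:proof}
Let $K$ and $c$ be as in Theorem \ref{thm:proof}. There is a tower
\[
\dots \to \cY_2 \to \cY_1 \to \cY_0=\cX_c
\]
of smooth curves over $O_K$ in which $\cY_n \to \cX_c$ is a finite \'etale Galois cover of degree $\ell^n$, and the preimage of $e$ in $\cY_n$ consists of $\ell^n$ disjoint sections. The genus of $\cY_n$ is $1+\ell^{n+1}(\ell-2)$.
\end{corollary}

\begin{proof}
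Since $\Delta$ is an infinite pro-$\ell$ group, it has a chain of open normal subgroups $\Delta=\Delta_0 \supset \Delta_1 \supset \cdots$ with $[\Delta:\Delta_n]=\ell^n$. Let $\cY_n \to \cX_c$ be the Galois cover with group $\Delta/\Delta_n$. It is smooth and projective over $O_K$. Its generic fiber is geometrically connected, because $\pi_1(\cX_{c,\Qb})$ maps onto $\Delta$. Hence all its fibers are geometrically connected. The section $e$ splits completely, because $e_*\pi_1(\Spec O_K)$ has trivial image in $\Delta$. By the Riemann--Hurwitz formula, the genus is $1+\ell^n((\ell-1)^2-1)$.
\end{proof}

We close with some comments on the range of the method. The automorphism $(u,v) \mapsto (\zeta u+1,\zeta v+1)$ of $\cX_c$ has order $\ell$. A fixed point would have both coordinates in $\{\infty,-1/\varpi\}$, and the proof of Lemma \ref{lmm:fibers} (1) shows that no fiber contains such a point. The quotient is therefore a smooth curve of genus $\ell-1$ over $O_K$ of which $\cX_c$ is an \'etale cover. Taking $\ell=7$, we see that Question \ref{q:pi} already has a negative answer in genus $6$. For $\ell \leq 5$, the two inequalities in \eqref{eq:num} are incompatible, and we do not know what happens in genus $2$ to $5$.

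The proof gives no useful bound for the degree of $K$, since both the index of $H$ and the point supplied by Theorem \ref{thm:Rumely} enter into it. Also, the genera in Corollary \ref{cor:proof} form a sparse set. It would be interesting to know whether there is a number field $K$ such that $\mathscr{C}(K,g)$ is nonempty for every $g \geq 2$.

\end{document}
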